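\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{{\bf Notation}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\K}{\mathsf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
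\newcommand{\pD}{{}^{\mathfrak p}\!D}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Connectedness theorems]{On connectedness theorems for Siegel and quaternionic unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Siegel modular variety of degree $m$ or, more generally, a connected Shimura variety attached to a skew-Hermitian form of rank $m$ over a totally indefinite quaternion algebra. We prove a Fulton--Hansen theorem for $X$. If a proper morphism from a normal variety to $X\times X$ has image of codimension at most $\lfloor m/2\rfloor-3$, then the inverse image of the diagonal is non-empty, and its connected components are determined by the monodromy. We give applications to intersections, immersions and branched coverings, and we prove a Barth--Larsen theorem with integral coefficients for local complete intersections in $X$. The proofs use the Lagrangian Grassmannians in the supersingular locus of a reduction of $X$.
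\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an integer $m\ge 6$ for the whole paper and put $h=\lfloor m/2\rfloor$. In characteristic $p$, the moduli space of principally polarized abelian varieties of dimension $m$ contains the supersingular locus. Li and Oort \cite{LO} showed that its irreducible components are counted by a class number. Terakado, Xue and Yu \cite{TXY} gave an explicit count for the Shimura varieties of quaternionic unitary groups at odd unramified primes. These results concern the universal family. It is natural to ask how the supersingular locus meets an arbitrary family, and what this says about the ambient variety. We will see that it forces the \emph{complex} Shimura variety to behave in small codimension like a projective space. The model is the following classical result.

\begin{thm}[\cite{Barth,Larsen,FH,FL}]\label{thm:classical}
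{\rm (1)} Let $f\colon Y\to\bbP^n\times\bbP^n$ be a proper morphism of varieties whose image has codimension less than $n$. Then the inverse image of the diagonal is non-empty and connected.

{\rm (2)} If $Y\subset\bbP^n_\C$ is a local complete intersection of pure codimension $c$, then $H^i(\bbP^n,Y;\Z)=0$ for $i\le n-2c+1$.
\end{thm}

There are analogues for homogeneous and almost homogeneous spaces \cite{Faltings,Sommese,KL}. There is also one for abelian varieties, due to Debarre \cite{Debarre}, in which connectedness holds after an isogeny. Their proofs use either a large group of automorphisms or the semipositivity of the tangent bundle, and a Shimura variety has neither. Lefschetz theorems for locally symmetric varieties have been proved for special subvarieties together with their Hecke translates; see for instance \cite{Venky}. Closer to our subject, Mondello and Salvati Manni \cite{MS} study when a complete intersection in a Siegel modular variety remains irreducible in all coverings.

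Our purpose is to prove analogues of Theorem~\ref{thm:classical} for all the Shimura varieties considered in \cite{TXY}. We assume nothing about global equations, normal bundles or Mumford--Tate groups.

Let $F$ be a totally real field of degree $d$, let $B$ be a totally indefinite quaternion $F$-algebra with a positive involution, and let $(V,\psi)$ be a $\Q$-valued skew-Hermitian $B$-module of rank $m$. Write $\bG$ for its group of similitudes and $\bG^1$ for its group of isometries. By a \emph{variety of type $C_m$} we mean a quotient
\[ X=\Gamma_X\backslash\mathfrak H_m^d, \]
where $\mathfrak H_m$ is the Siegel upper half space and $\Gamma_X\subset\bG^1(\Q)$ is a torsion-free arithmetic subgroup. It is smooth and quasi-projective. The Siegel modular varieties are the case $B=\Mat_2(\Q)$. Let $\Pi$ be the \'etale fundamental group of $X$, and let $\Delta\subset X\times X$ be the diagonal.

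\begin{thm}\label{main.1}
Let $X$ be a variety of type $C_m$, let $Y$ be a normal complex variety, and let $f\colon Y\to X\times X$ be a proper morphism with
\[ \codim f(Y)\le h-3 . \]
Then the image $H$ of $\pi_1(Y)$ in $\Pi\times\Pi$ is open, and the connected components of $f^{-1}(\Delta)$ are in bijection with the orbits of $H$ on $\Pi$ for the action $(a,b)\cdot x=axb^{-1}$. In particular $f^{-1}(\Delta)$ is always non-empty, and it is connected if $H=\Pi\times\Pi$.
\end{thm}

The bound $h-3$ cannot be replaced by $m-1$ (Remark~\ref{rem:sharp}). So it has the right order of magnitude, although we do not know the best constant. Theorem~\ref{main.1} has the same kind of consequences as its model \cite{FH,GL}.

\begin{cor}\label{main.2}
Let $X$ be a variety of type $C_m$.
\begin{itemize}
\item[(1)] Two closed subvarieties of $X$ whose codimensions add up to at most $h-3$ meet. If both are normal, their intersection is connected.
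\item[(2)] Let $f\colon Y\to X$ be a finite unramified morphism from a normal variety, with $2\codim f(Y)\le h-3$. Then $f$ lifts to a closed embedding of $Y$ into a finite \'etale cover of $X$.
\item[(3)] Let $f\colon Y\to X$ be a finite surjective morphism of degree $e$ from a normal variety, which factors through no connected \'etale cover of $X$ of degree greater than one. Then at least $\min(e,h-1)$ sheets come together at some point of $Y$. If $e\le h-2$, then $\pi_1(Y)\to\pi_1(X)$ is an isomorphism.
\end{itemize}
\end{cor}

The method also applies to cohomology. It allows singularities and torsion coefficients.

\begin{thm}\label{main.3}
Let $X$ be a variety of type $C_m$, and let $Y\subset X$ be a non-empty closed subset which is locally the zero set of $c\ge1$ functions. Then $H^i(X,Y;\Z)=0$ for $i<h-2c$. In particular $H^i(X,\Z)\to H^i(Y,\Z)$ is an isomorphism for $i\le h-2c-2$.
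\end{thm}

Both theorems are proved first in characteristic $p$ (Theorems~\ref{thm:FHp} and~\ref{thm:Bp}). Let $p$ be an odd prime which splits completely in $F$ and is unramified in $B$, and let $X_k$ be a connected component of the reduction at a principal level $N\ge3$ prime to $p$. Its supersingular locus contains a closed subset $T$, each of whose irreducible components is the image of a product $Z$ of $d$ Lagrangian Grassmannians $\LG(h,2h)$. The main step towards Theorem~\ref{main.1} is the following statement.

\begin{thm}\label{main.4}
Let $Y\to X_k$ be a finite morphism from a normal variety, with image of codimension at most $h-3$. Assume that $Y$ remains connected in every connected level cover of $X_k$. Then $Y\times_{X_k}Z$ is non-empty and connected for each of the products $Z$.
\end{thm}

Thus the class number which counts the components of $T$ also counts the connected components of the pullback of its normalization to any such family. This class number is given by the mass formulas of \cite[\S\S4.2--4.3]{TXY}.

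We outline the argument. Generalized Hasse invariants \cite{Boxer,GK} show that $T$ contains a set-theoretic complete intersection of dimension $h$. Hence $T$ detects connected components in small codimension. The idea of testing connectedness on small Ekedahl--Oort strata goes back to Oort \cite{Oort}. The Lagrangian Grassmannians come from the work of Harashita \cite{Harashita} and Hoeve \cite{Hoeve}, and we index them by a Bruhat--Tits building in the manner of Vollaard and Wedhorn \cite{VoW}. We show that the sets $\pi_0(Y\times_{X_k}Z)$ form a local system on a simply connected part of the building. They therefore define a finite set with an action of a $p$-arithmetic subgroup of the definite inner form of $\bG^1$. The congruence subgroup property for that group then gives Theorem~\ref{main.4}. Theorem~\ref{main.1} is thereby reduced to a connectedness theorem on the homogeneous variety $Z$, which we prove in all characteristics.

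\begin{notation}
Varieties are irreducible. For a scheme, $\pi_1$ is the \'etale fundamental group. We put $k=\overline{\F}_p$ and write $W$ for its ring of Witt vectors. In Sections~\ref{sec:LG}--\ref{sec:charp} schemes are of finite type over $k$, points are closed points, and cohomology is \'etale cohomology with coefficients in $\F_\ell$ for a prime $\ell\ne p$. Topological terms applied to a poset refer to its order complex.
\end{notation}

\section{Local lattices}\label{sec:lat}

\subsection{Vertex lattices}
Let $\mathbf N$ be the polarized isocrystal over $k$ of dimension $2m$ and slope $1/2$, with operators $\sF$ and $\sV$. For a $W$-lattice $L\subset\mathbf N$ with dual $L^\vee$ we have $(\sF L)^\vee=\sV^{-1}L^\vee$ and $(\sV L)^\vee=\sF^{-1}L^\vee$.

\begin{defn}
A \emph{vertex lattice} is a $W$-lattice $\Lambda\subset\mathbf N$ such that
\[ \sF\Lambda=\sV\Lambda\subset\Lambda^\vee\subset\Lambda . \]
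Its \emph{type} $t(\Lambda)\in\{0,\dots,h\}$ is half the length of $\Lambda/\Lambda^\vee$. Let $\cQ$ be the set of vertex lattices ordered by inclusion, and let $\cP\subset\cQ$ consist of those of type at least $h-2$.
\end{defn}

The fixed vectors of $\sV^{-1}\sF$ form a Hermitian space of rank $m$ over the quaternion division algebra over $\Q_p$. The vertex lattices of type $t$ correspond to the lattices in this space which are isometric to the lattice $L_t$ of \cite[\S4.3]{TXY}. By the description of buildings in terms of lattices \cite{BT}, the poset $\cQ$ is the Bruhat--Tits building of the unitary group. In particular it is contractible and locally finite.

The map $\Lambda'\mapsto\sF\Lambda'/\sF\Lambda$ identifies $\cQ_{>\Lambda}$ with the poset of non-zero totally isotropic subspaces of the Hermitian $\F_{p^2}$-space underlying $\Lambda^\vee/\sF\Lambda$. This space has dimension $m-2t(\Lambda)$. By the Solomon--Tits theorem, $\cQ_{>\Lambda}$ is homotopy equivalent to a wedge of spheres of dimension $h-t(\Lambda)-1$.

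\begin{lemma}\label{lem:poset}
The poset $\cP$ is connected and simply connected. For each $\Lambda\in\cQ$, the poset $\cP_{\ge\Lambda}$ is non-empty and connected.
\end{lemma}

\begin{proof}
Let $\cU$ be $\cQ$ or $\cQ_{\ge\Lambda}$; both are contractible. Let $\cU^j$ consist of its elements of type at least $j$. Then $\cU^j$ is obtained from $\cU^{j+1}$ by attaching a cone over $\cQ_{>\Lambda'}$ for each $\Lambda'\in\cU$ of type $j$. For $j\le h-3$ the bases of these cones are connected and simply connected. Hence $\cU^{h-2}$ has the same $\pi_0$ and $\pi_1$ as $\cU$.
\end{proof}

The polarization, multiplied by $p$, makes $\Lambda/\Lambda^\vee$ a symplectic $k$-space. Let $Z_\Lambda=\LG(\Lambda/\Lambda^\vee)$ be its Lagrangian Grassmannian. The points of $Z_\Lambda$ are the self-dual lattices $M\subset\Lambda$, and each of them is stable under $\sF$ and $\sV$. An intersection of vertex lattices containing such an $M$ is again a vertex lattice. So there is a smallest one, which we denote by $\Lambda(M)$.

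\subsection{Small Ekedahl--Oort types}
We call a principally polarized Dieudonn\'e module $M$ of rank $2m$ \emph{small} if it is supersingular and lies in a vertex lattice of $M[1/p]$. The \emph{length} of $M$ is the dimension of the Ekedahl--Oort stratum of $M/pM$ in the Siegel moduli space. The next lemma is contained in \cite{Harashita,Hoeve}. We include a short proof.

\begin{lemma}\label{lem:small}
Whether $M$ is small depends only on $M/pM$ with its operators and pairing. If $M$ has length at most $h$, then it is small.
\end{lemma}

\begin{proof}
The module $M$ is small if and only if it has a submodule $L$ of colength $h$ such that
\begin{equation}\label{eq:L}
\sF M+\sV M\subset L,\qquad \sF L=\sV L,\qquad pL^\vee\subset\sV L .
\end{equation}
Indeed, if $M$ is small we take $L=\Lambda^\vee$ with $\Lambda\supset M$ of type $h$. Conversely, \eqref{eq:L} gives $\sF^2L=pL$ and shows that $L^\vee$ is a vertex lattice. Under the first condition, the lattices $\sF L$, $\sV L$ and $pL^\vee$ lie between $pM$ and $M$. So \eqref{eq:L} is a condition on the subspace $L/pM$ of $M/pM$. This proves the first assertion.

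By \cite{Oort} there is a final filtration $pM=M_0\subset\dots\subset M_{2m}=M$. It satisfies $pM_i^\vee=M_{2m-i}$ and $\sV M_i+pM=M_{\varphi(i)}$, where $\varphi$ is non-decreasing and $\varphi(2m-i)=m-i+\varphi(i)$ for $i\le m$. The length of $M$ is $\sum_{i\le m}\varphi(i)$. (Some conventions exchange $\sF$ and $\sV$, which does not affect \eqref{eq:L}.)

Suppose that the length is at most $h$, and let $i\le m-h$. Then $\varphi(i)=0$, so $M_i\subset\sF M$ and dually $M_{2m-i}\supset\sF M$. Thus $\sV M_{2m-i}$ contains $pM$. We obtain
\[ \sV M_{2m-i}=M_{m-i}\qquad\text{and, dually,}\qquad \sF M_{m+i}=M_i . \]
Put $L=M_{2m-h}$. It contains $\sF M$ and $M_m=\sV M$. Taking $i=h$ in the first equality and $i=m-h$ in the second, we find $\sV L=\sF L=M_{m-h}\supset M_h=pL^\vee$.
\end{proof}

\section{Finite morphisms to Lagrangian Grassmannians}\label{sec:LG}

\subsection{Ample sections and skeleta}

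\begin{defn}
A scheme $C$ has \emph{property $(P_e)$} if, for each point $x$, the scheme $\Spec\widehat{\mathcal O}_{C,x}$ has all its irreducible components of dimension at least $e$, and is not disconnected by any closed subset of dimension less than $e-1$. A finite morphism from $C$ to a smooth variety $Z$ has \emph{defect at most $c$} if $C$ has property $(P_{\dim Z-c})$.
\end{defn}

A normal variety of dimension $e$ has $(P_e)$, since its complete local rings are domains. If $C$ has $(P_e)$ and $Z'$ is a smooth variety, then $C\times Z'$ has $(P_{e+\dim Z'})$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, a closed subset of $C$ which is locally the zero set of $s$ functions has $(P_{e-s})$.

For a morphism $Z'\to Z$ of smooth varieties, $C\times_ZZ'$ is locally defined in $C\times Z'$ by $\dim Z$ equations. Therefore \emph{having defect at most $c$ is preserved by base change along any morphism of smooth varieties.} We also note that, in a connected scheme with $(P_e)$, any two irreducible components are joined by a chain of components whose consecutive members meet in dimension at least $e-1$.

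We write $\pD^{\ge e}$ for the constructible complexes lying in perverse degrees at least $e$. The constant sheaf on a smooth variety of dimension $n$ belongs to $\pD^{\ge n}$. Let $K\in\pD^{\ge e}$. By Artin's theorem \cite[\S4.1]{BBD}, we have $H^i_c(U,K)=0$ for $i<e$ if $U$ is an affine open subset, and the restriction of $K$ to a locally principal closed subscheme lies in $\pD^{\ge e-1}$.

\begin{lemma}\label{lem:lef}
Let $Z$ be a projective scheme, and let $\Sigma\subset Z$ be the common zero set of $s$ sections of ample line bundles.
\begin{itemize}
\item[(1)] If $f\colon C\to Z$ is finite and $C$ has $(P_e)$ with $e>s$, then $\pi_0(f^{-1}\Sigma)\to\pi_0(C)$ is bijective.
\item[(2)] If $K\in\pD^{\ge e}(Z)$, then $H^i(Z,K)\to H^i(\Sigma,K)$ is injective for $i\le e-s$ and bijective for $i<e-s$.
\end{itemize}
\end{lemma}

\begin{proof}
By induction we may assume $s=1$. In (1), each irreducible component of $C$ has dimension at least two, so it meets $f^{-1}\Sigma$ in a non-empty connected set. Two components which meet in dimension at least one have a common point on $f^{-1}\Sigma$. This gives (1). Assertion (2) holds because $Z\setminus\Sigma$ is affine.
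\end{proof}

Let $Z$ be a projective scheme with an ample line bundle $\omega$. A \emph{Hasse stratification} is a finite stratification $Z=\bigsqcup Z_w$, with integers $0\le l(w)\le\dim Z$, having two properties. The set $\overline Z_w\setminus Z_w$ meets only strata with a smaller value of $l$, and it is the zero set of a section of a positive power of $\omega$ on the reduced scheme $\overline Z_w$. The closed set $\Sigma_n=\bigcup_{l(w)\le n}Z_w$ is the \emph{$n$-skeleton}.

A product of two Hasse stratifications is again one. The Bruhat decomposition of a flag variety is an example, with $l$ the dimension and with extremal weight vectors as sections.

\begin{lemma}\label{lem:skel}
For a Hasse stratification there are sections $a_j$ of positive powers of $\omega$ on $Z$ such that $\Sigma_{j-1}=\Sigma_j\cap\{a_j=0\}$. In particular $\Sigma_n$ is the common zero set of $\dim Z-n$ such sections.
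\end{lemma}

\begin{proof}
This is the gluing argument of \cite[\S1.6]{Boxer}. If $l(w)=j$, then $Z_w$ is open in $\Sigma_j$. A power of the given section on $\overline Z_w$ vanishes on the scheme-theoretic intersection with $\Sigma_j\setminus Z_w$, so it extends by zero to $\Sigma_j$. A sum of suitable powers of these extensions has zero set $\Sigma_{j-1}$. A power of that sum lifts to $Z$, because $\omega$ is ample.
\end{proof}

\subsection{Faces}
In the rest of this section $Z=\prod_v\LG(E_v)$ is a finite product of Lagrangian Grassmannians, and $G=\prod_v\Sp(E_v)$. The \emph{width} of $Z$ is the minimum of the numbers $\frac12\dim E_v$. A \emph{face} of $Z$ is a subvariety $\prod_v\LG(I_v^\perp/I_v)$, where each $I_v\subset E_v$ is totally isotropic.

\begin{lemma}\label{lem:face}
Let $Z'\subset Z$ be a face of width $n$.
\begin{itemize}
\item[(1)] If $f\colon C\to Z$ has defect at most $c$ and $c<n$, then $\pi_0(f^{-1}Z')\to\pi_0(C)$ is bijective.
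\item[(2)] Let $c\ge1$, and let $S_2\subset S_1\subset Z$ be closed subsets which are locally the zero sets of $2c$ and $c$ functions respectively. Then
\[ H^i(S_1,S_2)\simeq H^i(S_1\cap Z',S_2\cap Z')\qquad\text{for } i\le n-2c. \]
\end{itemize}
\end{lemma}

\begin{proof}
Choose a Borel subgroup of $G$ which stabilizes $Z'$. The Schubert cells of $\LG(j,2j)$ are indexed by the strict partitions with parts at most $j$, and the dimension of a cell is the size of its partition. The face $\LG(j',2j')$ is the union of the cells whose parts are at most $j'$. Hence $Z$ and $Z'$ have the same $n$-skeleton. Assertion (1) follows by applying Lemmas~\ref{lem:skel} and~\ref{lem:lef}(1) to both $Z$ and $Z'$.

For (2), let $K$ be the kernel of $\F_{\ell,S_1}\to\F_{\ell,S_2}$. It lies in $\pD^{\ge\dim Z-2c+1}$, and its restriction to $Z'$ lies in $\pD^{\ge\dim Z'-2c+1}$. By Lemma~\ref{lem:lef}(2), both groups restrict isomorphically to the common $n$-skeleton when $i\le n-2c$.
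\end{proof}

\subsection{Moving by the symplectic group}
In characteristic zero, results like the next two are due to Faltings \cite{Faltings} and Sommese \cite{Sommese}. We need them for subschemes in characteristic $p$ which need not lift. We keep the classical idea of moving by $G$, and we compare different translates by restricting them to a face.

\begin{prop}\label{prop:FHLG}
Let $Z$ have width $j$. Suppose that $f=(f_1,f_2)\colon C\to Z\times Z$ has defect at most $j-3$, and that $C$ is non-empty and connected. Then the inverse image of the diagonal is non-empty and connected.
\end{prop}

\begin{proof}
Put $\cC=\{(x,g)\in C\times G\mid f_2(x)=gf_1(x)\}$. This is a locally trivial bundle over $C$ whose fiber is a parabolic subgroup, so it is non-empty and connected. It is proper over $G$. We must show that its fiber $\cC_1$ over the identity is non-empty and connected. By base change, each $f_1\colon\cC_g\to Z$ has defect at most $j-3$.

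We use the following fact. Let $\cB\to P$ be proper, and let $\cB'\subset\cB$ be a closed subset which induces a bijection on $\pi_0$ in every fiber. Then $\pi_0(\cB')=\pi_0(\cB)$, because $\cB'$ and $\cB$ both map onto the Stein factorization of $\cB\to P$ with connected fibers.

Call a morphism $\gamma\colon P\to G$ from a variety \emph{split} if $\pi_0(\cC_{\gamma(t)})\to\pi_0(\gamma^*\cC)$ is bijective for every $t\in P$. Let $U$ be a root subgroup of $G$, or one of the coordinate subgroups $\mathbb G_m$ of the diagonal torus. We claim that if $\gamma$ is split, then so is
\[ \gamma'\colon P\times U\to G,\qquad (t,u)\mapsto\gamma(t)u . \]
The group $U$ lies in $\Sp(E')$ for a non-degenerate subspace $E'$ of dimension at most four in one of the $E_v$, and it stabilizes a Lagrangian subspace of $E'$. So it fixes pointwise a face $Z'$ of width at least $j-2$. Put $\cA=\gamma^*\cC$ and $\cB=\gamma'^*\cC$. Let $\cA'\subset\cA$ and $\cB'\subset\cB$ be defined by the condition $f_1(x)\in Z'$. Then $\cB'=\cA'\times U$. By Lemma~\ref{lem:face}(1), both inclusions induce bijections on $\pi_0$ in every fiber, and hence on $\pi_0$ of the total spaces. This identifies the map $\pi_0(\cB_{(t,u)})\to\pi_0(\cB)$ with the map $\pi_0(\cA_t)\to\pi_0(\cA)$, and proves the claim.

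The big cell of $G$ is, as a variety, a product of such groups $U$. Starting from a point and applying the claim repeatedly, we see that every left translate $O$ of the big cell is split. So each connected component of $\cC|_O$ has non-empty connected fibers over $O$, and it remains connected over any non-empty open subset of $O$. The translates cover $G$, and any three of them meet. The decompositions of the $\cC|_O$ therefore glue to a partition of $\cC$ into open subsets, each with non-empty connected fibers over $G$. Since $\cC$ is non-empty and connected, there is exactly one such subset.
\end{proof}

\begin{prop}\label{prop:BLG}
Let $Z$ have width $j$, and let $S\subset Z$ be a non-empty closed subset which is locally the zero set of $c\ge1$ functions. Then $H^i(Z,S)=0$ for $i<j-2c$.
\end{prop}

\begin{proof}
Let $i<j-2c$, and put $S_g=g^{-1}S$ for $g\in G$. A transvection $t$ in one factor of $G$ fixes pointwise a face $Z'$ of width at least $j-1$. Then $S_{gt}\cap Z'=S_g\cap Z'$, and Lemma~\ref{lem:face}(2) gives
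\[ H^i(S_{gt},S_{gt}\cap S)\simeq H^i(S_g,S_g\cap S). \]
The right side is zero for $g=1$. As transvections generate $G$, it is zero for all $g$.

Let $P=\{(z,g)\in Z\times G\mid gz\in S\}$, with projection $q\colon P\to Z$. Let $K$ be the extension by zero of the constant sheaf on $Z\setminus S$. Proper base change for $P\to G$ shows that $H^i(P,q^*K)=0$ for $i<j-2c$. On the other hand, $q$ is a Zariski locally trivial bundle with a non-empty fiber $\Phi$. Its Leray spectral sequence therefore has $E_2^{a,b}=H^a(Z,K)\otimes H^b(\Phi)$. If $a$ is the least integer with $H^a(Z,K)\ne0$, then $E_2^{a,0}$ is non-zero and survives. Hence $a\ge j-2c$.
\end{proof}

\section{Moduli spaces and the small supersingular locus}\label{sec:moduli}

\subsection{Moduli spaces}
Choose a maximal order $O_B\subset B$ and an $O_B$-lattice in $V$. For $N\ge3$, let $\K(N)\subset\bG(\A_f)$ be the corresponding principal congruence subgroup. Let $\bM_N$ be the PEL moduli scheme of level $\K(N)$; see \cite{Lan} and \cite[\S3.5]{TXY}. It is defined and smooth at the primes not dividing $N$ at which $B$ is unramified, $O_B$ is stable under the involution, and the lattice is self-dual. We take $p$ to be such a prime, and assume that it is odd and splits completely in $F$.

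In this section and the next, $X$ is a connected component of $\bM_N\otimes k$, or a product of two such components. A \emph{level cover} of $X$ is a connected component of its inverse image in $\bM_{N'}\otimes k$, or in the square of that scheme, where $N\mid N'$ and $p\nmid N'$. Let $X^*$ be the closure of $X$ in the minimal compactification, or in its square. It is a projective variety.

Let $\Omega$ be the set of places of $F$ above $p$, taken twice if $X$ is a product. By Morita equivalence \cite[\S2.3]{TXY}, the Dieudonn\'e module at a point of $X$ amounts to a tuple $(M_v)_{v\in\Omega}$ of principally polarized Dieudonn\'e modules of rank $2m$. The Ekedahl--Oort stratum through the point is equidimensional, and its dimension $l$ is the sum of the lengths of the $M_v$ \cite{ViW}.

By a theorem of Boxer \cite[\S\S1.4--1.6]{Boxer}, also proved in \cite{GK}, the Ekedahl--Oort stratification extends to a Hasse stratification of the minimal compactification, for the Hodge line bundle and the function $l$. The types which occur on the boundary have positive $p$-rank. We write $\Sigma\subset X^*$ for the $h$-skeleton.

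\begin{defn}
The \emph{small supersingular locus} $T\subset X$ is the set of points at which all the $M_v$ are small.
\end{defn}

From now on $\cQ$ and $\cP$ denote the products over $\Omega$ of the posets of Section~\ref{sec:lat}. Lemma~\ref{lem:poset} remains true for them. For $\Lambda=(\Lambda_v)\in\cQ$ put $Z_\Lambda=\prod_vZ_{\Lambda_v}$. If $\Lambda'\le\Lambda$, then $Z_{\Lambda'}$ is a face of $Z_\Lambda$, of width $\min_vt(\Lambda'_v)$. Let $\wt T=\bigcup_\Lambda Z_\Lambda$, the union being taken in the set of tuples of lattices.

\subsection{Uniformization}
We need the following case of the congruence subgroup property.

\begin{thm}[{\cite[Ch.~9]{PlR}, \cite{PrR}}]\label{thm:csp}
Consider an absolutely almost simple, simply connected group of type $C_m$ over a number field. Let $S$ be a finite set of places containing the archimedean ones, such that the $S$-rank is at least two. Assume that $S$ contains a finite place, or a real place at which the group is split. Then every $S$-arithmetic subgroup is an $S$-congruence subgroup.
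\end{thm}

For anisotropic groups of this type, the centrality of the congruence kernel is due to Rapinchuk and Tomanov. Its triviality then follows from \cite[Theorems 2 and 3]{PrR}.

\begin{prop}\label{prop:T}
{\rm (1)} There is a group $\Gamma$ acting freely and compatibly on $\wt T$ and $\cQ$, with finitely many orbits on $\cQ$, and there is a surjection $u\colon\wt T\to T$ whose fibers are the $\Gamma$-orbits. Its restrictions $u_\Lambda\colon Z_\Lambda\to X$ are finite morphisms. In particular $T$ is projective.

{\rm (2)} We have $\Sigma\subset T$. The set $\Sigma$ is cut out in $X^*$ by $\dim X-h$ sections of ample line bundles, and in $T$ by $\dim T-h$ such sections.

{\rm (3)} Every subgroup of finite index in $\Gamma$ contains the group $\Gamma'$ attached to a level cover $X'$, for a map $u'\colon\wt T\to X'$ which lifts $u$.
\end{prop}

In (1), the variety $Z_\Lambda$ may have to be replaced by a Frobenius twist, which is again a product of Lagrangian Grassmannians. We suppress these twists. A finite universal homeomorphism does not affect connected components, property $(P_e)$ or \'etale cohomology.

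\begin{proof}
Lemma~\ref{lem:small} shows that $\Sigma$ avoids the boundary and lies in $T$. Lemma~\ref{lem:skel} gives its description in $X^*$. Applying Lemma~\ref{lem:lef}(1) to the normalization of $X^*$, we see that $\Sigma$ is non-empty and connected.

For (1) and (3) we may assume that $X$ is a component of $\bM_N\otimes k$. We use the uniformization theorem of Rapoport and Zink \cite[Theorem 6.30]{RZ}, in the form for perfect schemes recalled in \cite[\S4.2]{TXY}. It presents the supersingular locus as a finite disjoint union of quotients of the space of tuples of self-dual Dieudonn\'e lattices, by groups of the form
\[ \Gamma=I^1(\Q)\cap g\K^p(N)g^{-1},\qquad g\in\bG(\A_f^p). \]
Here $I^1$ is the restriction of scalars of the unitary group of a totally definite quaternion Hermitian form of rank $m$ over $F$. It has rank $h$ at each $v\mid p$.

The group $\Gamma$ is torsion-free since $N\ge3$, and it is discrete and cocompact in $I^1(\Q_p)$. So it acts freely on tuples of lattices, and it has finitely many orbits on $\cQ$. Only finitely many translates of $Z_\Lambda$ meet $Z_\Lambda$, so $u_\Lambda$ is finite. The set $\wt T$ is connected because $\cQ$ is. Thus $T$ is a finite disjoint union of closed sets $\Gamma\backslash\wt T$. Each of them contains a superspecial point and therefore meets $\Sigma$. As $\Sigma$ is connected, there is only one. This proves (1).

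By Theorem~\ref{thm:csp}, a subgroup of finite index in $\Gamma$ contains $\Gamma'=I^1(\Q)\cap g\K^p(N')g^{-1}$ for some multiple $N'$ of $N$ prime to $p$. Let $X'$ be the component of $\bM_{N'}\otimes k$ which contains the image of $\wt T\times\{g\}$. This proves (3).

Finally, $T$ is a union of Ekedahl--Oort strata of $X$, by Lemma~\ref{lem:small}. So it lies in the $(\dim T)$-skeleton, and the sections $a_j$ of Lemma~\ref{lem:skel} with $h<j\le\dim T$ cut out $\Sigma$ in $T$.
\end{proof}

\section{Connected components in characteristic $p$}\label{sec:charp}

For a scheme $Y$ over $X$ and $\Lambda\in\cQ$ we put $Y_\Lambda=Y\times_XZ_\Lambda$. Suppose that $Y\to X$ has defect at most $h-3$. Then so does each $Y_\Lambda\to Z_\Lambda$, and Lemma~\ref{lem:face}(1) gives
\begin{equation}\label{eq:loc}
\pi_0(Y_{\Lambda'})\xrightarrow{\ \sim\ }\pi_0(Y_\Lambda)\qquad\text{for all }\Lambda'\le\Lambda\text{ in }\cP .
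\end{equation}
Since $\cP$ is connected and simply connected, these sets are all canonically identified with one finite set $A(Y)$. For $a\in A(Y)$ we write $Y_{\Lambda,a}$ for the corresponding component of $Y_\Lambda$. An element $\gamma\in\Gamma$ gives isomorphisms $Y_\Lambda\simeq Y_{\gamma\Lambda}$ over $Y$, compatible with inclusions. So $\Gamma$ acts on $A(Y)$.

\subsection{Proof of Theorem~\ref{main.4}}
We prove a more precise statement, which also covers the case where $X$ is a product.

\begin{prop}\label{prop:key}
Let $f\colon Y\to X$ be finite, where $Y$ is normal of pure dimension $\dim X-c$ and $c\le h-3$. Then
\[ \pi_0(Y)\simeq\Gamma\backslash A(Y). \]
Moreover, for every level cover $X'$ the scheme $Y\times_XX'$ has at most $|A(Y)|$ connected components. If all these schemes are non-empty and connected, then $|A(Y)|=1$.
\end{prop}

\begin{proof}
For $a\in A(Y)$, let $Y_a\subset Y$ be the union of the images of the $Y_{\Lambda,a}$ for $\Lambda\in\cP$. It is connected because $\cP$ is, and it depends only on the orbit $\Gamma a$. It is closed, because there are only finitely many pairs $(\Lambda,a)$ modulo $\Gamma$. The sets $Y_a$ cover $f^{-1}(T)$.

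Suppose that $y\in Y_a\cap Y_{a'}$. Lift it to points $(y,M)\in Y_{\Lambda,a}$ and $(y,M')\in Y_{\Lambda',a'}$. Then $u(M)=u(M')$. After translating $(\Lambda',a',M')$ by an element of $\Gamma$, we may assume that $M'=M$. The point $(y,M)$ lies in $Y_{\Lambda''}$ for every $\Lambda''$ in the connected poset $\cP_{\ge\Lambda(M)}$, which contains $\Lambda$ and $\Lambda'$. Hence $a=a'$. We conclude that $\pi_0(f^{-1}T)=\Gamma\backslash A(Y)$.

Now consider the maps
\[ \pi_0(f^{-1}\Sigma)\longrightarrow\pi_0(f^{-1}T)\longrightarrow\pi_0(Y). \]
For maximal $\Lambda$, the scheme $Y_{\Lambda,a}$ is finite over $T$ and has dimension at least $\dim T-c$. By Proposition~\ref{prop:T}(2) its image meets $\Sigma$. So the first map is surjective. Let $Y^*$ be the normalization of $X^*$ in $Y$. It is normal and finite over $X^*$, and it has the same connected components as $Y$. Since $\Sigma\subset X$, the inverse image of $\Sigma$ in $Y^*$ is $f^{-1}\Sigma$. By Lemma~\ref{lem:lef}(1) the composite map is bijective. Hence both maps are bijective, which proves the first assertion.

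The level covers of a given level $N'$ are isomorphic over $X$, since $\bM_{N'}\to\bM_N$ is Galois. So we may assume that $u$ lifts to $X'$. For $Y'=Y\times_XX'$ we then have $Y'_\Lambda=Y_\Lambda$, and the first assertion gives $\pi_0(Y')=\Gamma'\backslash A(Y)$. This proves the bound. By Proposition~\ref{prop:T}(3) we can choose $X'$ so that $\Gamma'$ acts trivially on $A(Y)$, and the last assertion follows.
\end{proof}

\subsection{The inverse image of the diagonal}
In the rest of this section, $X$ is a connected component of $\bM_N\otimes k$.

\begin{thm}\label{thm:FHp}
Let $f\colon Y\to X\times X$ be a finite morphism from a normal variety, with image of codimension $c\le h-3$. Assume that $Y$ remains connected in every level cover of $X\times X$. Then $D=f^{-1}(\Delta)$ is non-empty and connected.
\end{thm}

\begin{proof}
By base change, $D\to X$ has defect at most $c$. Let $\Lambda\in\cP$ be maximal, so that $Z_\Lambda$ has width $h$. By Proposition~\ref{prop:key} for $X\times X$, the pullback of $Y$ to $Z_\Lambda\times Z_\Lambda$ is non-empty and connected. It has defect at most $c$, and its part over the diagonal is $D_\Lambda$. So $D_\Lambda$ is non-empty and connected by Proposition~\ref{prop:FHLG}. By \eqref{eq:loc} the same holds for every $\Lambda\in\cP$. As $\cP$ is connected, the inverse image of $T$ in $D$ is non-empty and connected.

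Each irreducible component of $D$ has a closed image of codimension at most $c$ in $X$. The closure of this image in $X^*$ meets $\Sigma$, and $\Sigma\subset T\subset X$. So each component meets the inverse image of $T$, and $D$ is connected.
\end{proof}

\subsection{Cohomology}

\begin{thm}\label{thm:Bp}
Let $Y\subset X$ be a non-empty closed subset which is locally the zero set of $c\ge1$ functions. Then $H^i(X,Y;\F_\ell)=0$ for $i<h-2c$.
\end{thm}

\begin{proof}
The case $i=0$ is clear. So we may assume that $h\ge2c+2$, and then $c\le h-3$. The inclusion $Y\to X$ has defect at most $c$, and $Y$ meets $\Sigma$. By \eqref{eq:loc} and Lemma~\ref{lem:face}(1), the set $Y_\Lambda$ is non-empty whenever $Z_\Lambda$ has width greater than $c$. Let $K$ be the extension by zero of the constant sheaf on $X\setminus Y$. For any $\Lambda\in\cQ$, Proposition~\ref{prop:BLG} now gives
\begin{equation}\label{eq:van}
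H^i(Z_\Lambda,u_\Lambda^*K)=0\qquad\text{for } i<\min_vt(\Lambda_v)-2c .
\end{equation}

We have $K\in\pD^{\ge\dim X-c+1}$. The same holds for its derived direct image on $X^*$, since direct image by an open immersion is left $t$-exact. By Lemma~\ref{lem:lef}(2), the map $H^i(X,K)\to H^i(\Sigma,K)$ is injective for $i\le h-c+1$. It factors through $H^i(T,K)$. So it suffices to prove that $H^i(T,K)=0$ for $i<h-2c$.

Define a complex of sheaves on $T$ by
\[ \cK^r=\bigoplus_{(\Lambda_0<\dots<\Lambda_r)\bmod\Gamma}u_{\Lambda_0*}u_{\Lambda_0}^*K , \]
where the sum runs over the orbits of chains in $\cQ$, with the simplicial differential. Because $\Gamma$ acts freely, its stalk at $u(M)$ is the cochain complex of $\cQ_{\ge\Lambda(M)}$ with coefficients in $K_{u(M)}$. That poset has a least element. Hence $\cK^\bullet$ is a resolution of $K|_T$.

Filter $\cK^\bullet$ by the sum of the types of the components of $\Lambda_0$. The graded pieces are direct sums of complexes
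\begin{equation}\label{eq:gr}
u_{\Lambda*}u_\Lambda^*K\otimes C^\bullet(\cQ_{\ge\Lambda},\cQ_{>\Lambda}).
\end{equation}
The poset $\cQ_{>\Lambda}$ is homotopy equivalent to the join of the corresponding posets for the $\Lambda_v$. By the Solomon--Tits theorem, the second factor in \eqref{eq:gr} therefore has cohomology only in degree
\[ \sum_v\bigl(h-t(\Lambda_v)\bigr)\ \ge\ h-\min_vt(\Lambda_v). \]
Together with \eqref{eq:van}, this shows that \eqref{eq:gr} has no hypercohomology in degrees less than $h-2c$.
\end{proof}

\section{Complex Shimura varieties}

\subsection{Specialization}\label{ss:spec}
Let $X$ now be a complex variety of type $C_m$. Choose the $O_B$-lattice in $V$ to be stable under $\Gamma_X$. By Theorem~\ref{thm:csp}, the group $\Gamma(N)=\bG^1(\Q)\cap\K(N)$ is a normal subgroup of $\Gamma_X$ for every sufficiently divisible $N$. The quotient $X(N)=\Gamma(N)\backslash\mathfrak H_m^d$ is a connected component of $\bM_N\otimes\C$. By the same theorem and strong approximation, its fundamental group is
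\[ \Pi(N)=\bG^1(\A_f)\cap\K(N), \]
and these groups form a basis of neighborhoods of the identity in $\Pi$.

Let $Y\to X(N)^2$ be a finite morphism from a normal variety. Spread it out over a subring $R\subset\C$ which is smooth over $\Z$. After localizing $R$, the geometric fibers of $Y$ are normal varieties of the same dimension, and the geometric fibers of the inverse image of the diagonal all have the same number of connected components. For all but finitely many $p$, there is a homomorphism $R\to k$. In particular there is one for infinitely many primes as in Section~\ref{sec:moduli}. We obtain $Y_k\to X(N)_k^2$.

We may also arrange that $Y$ and $X(N)^2$ have fiberwise dense smooth open subsets which admit relative normal crossings compactifications over $R$. Finite \'etale covers of these open subsets over $R[1/N']$ are tamely ramified along the boundary, because $R$ has generic characteristic zero. Hence the number of connected components of their geometric fibers is constant \cite[XIII, \S2]{SGA1}. Apply this to the Galois cover $\bM_{N'}^2\to\bM_N^2$, pulled back to $Y$ and to $X(N)^2$, and divide one number by the other. We find:
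\begin{itemize}
\item[$(*)$] For $p\nmid N'$, the number of connected components of the pullback of $Y_k$ to a level cover of level $N'$ is the index of the image of $\pi_1(Y)$ in $(\Pi(N)/\Pi(N'))^2$.
\end{itemize}

\subsection{Proof of Theorem~\ref{main.1}}
Passing to the Stein factorization changes neither $H$ nor $\pi_0(f^{-1}\Delta)$. So we may assume that $f$ is finite.

To see that $H$ is open, we may replace $X$ by $X(N)$ and $Y$ by a component of its pullback. Then $\Pi^2$ is a product over all primes $p$ of compact $p$-adic Lie groups $\Pi^2_p$. By $(*)$ and Proposition~\ref{prop:key}, the subgroup $H\cdot\Pi_p^2$ has finite index in $\Pi^2$ for infinitely many $p$. The group $\Pi_p^2$ has an open pro-$p$ subgroup. For each of these primes, the supernatural number $[\Pi^2:H]$ therefore divides an integer times $p^\infty$. Using two different primes, we see that it is finite.

Return to the original $X$, and choose $N$ with $\Pi(N)^2\subset H$. The cover $X(N)\to X$ is Galois with group $Q=\Pi/\Pi(N)$. Let $\overline H$ be the image of $H$ in $Q\times Q$, and let $Y'$ be the pullback of $Y$ to $X(N)^2$. Then $\pi_0(Y')=(Q\times Q)/\overline H$, and the fundamental group of each component of $Y'$ maps onto $\Pi(N)^2$.

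Let $D'\subset Y'$ be the inverse image of the diagonal of $X(N)$. By $(*)$, Theorem~\ref{thm:FHp} applies to a specialization of each component of $Y'$. Hence each component meets $D'$ in a non-empty connected set, that is, $\pi_0(D')=\pi_0(Y')$. Now $f^{-1}(\Delta)$ is the quotient of $D'$ by the diagonal subgroup $Q\subset Q\times Q$. Therefore
\[ \pi_0(f^{-1}\Delta)=Q\backslash(Q\times Q)/\overline H . \]
This is the set of orbits of $\overline H$ on $Q$, or equivalently of $H$ on $\Pi$. \qed

\subsection{Proof of Theorem~\ref{main.3}}
Fix a prime $\ell$. Let $Y'$ be the inverse image of $Y$ in a cover $X(N)$ of $X$. Spread out $Y'$ and its local equations as in Section~\ref{ss:spec}. By the comparison theorem and generic base change \cite[Th.~finitude]{SGA4h}, the pair $(X(N),Y')$ has the same $\F_\ell$-cohomology as its specializations, once $R$ is suitably localized. So $H^i(X(N),Y';\F_\ell)=0$ for $i<h-2c$, by Theorem~\ref{thm:Bp}. The Hochschild--Serre spectral sequence gives the same vanishing for $(X,Y)$.

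This holds for every $\ell$, and the groups $H_i(X,Y;\Z)$ are finitely generated. Hence they vanish for $i<h-2c$, and so do the groups $H^i(X,Y;\Z)$. \qed

\subsection{Proof of Corollary~\ref{main.2}}
The deductions follow \cite{FH} and \cite{GL}. Note that a connected finite \'etale cover of $X$ is again a variety of type $C_m$.

(1) Let $Y_1$ and $Y_2$ be the subvarieties. They meet, by Theorem~\ref{main.1} for the product of their normalizations. Suppose that both are normal and that $\codim Y_1\le\codim Y_2$. The inverse image of $Y_1$ in a connected finite \'etale cover is normal, and any two of its irreducible components meet by what we have just shown. So it is connected. Thus $\pi_1(Y_1)\to\Pi$ is surjective, and the group $H$ attached to $Y_1\times Y_2$ is transitive on $\Pi$.

(2) Theorem~\ref{main.1} for $f\times\mathrm{id}_X$ shows that the image of $\pi_1(Y)$ in $\Pi$ is open. Lift $f$ to the corresponding cover $X'$. By Theorem~\ref{main.1} for $Y\times Y\to X'\times X'$, the scheme $Y\times_{X'}Y$ is connected. The diagonal of $Y$ is an open and closed subscheme of it, since $f$ is unramified. So $Y\to X'$ is a proper monomorphism, and hence a closed embedding.

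(3) Let $e_f(y)$ be the local degree of $f$ at $y$. We recall its properties from \cite{GL}. It is upper semicontinuous, and its sum over each fiber is $e$. If pairs of distinct points with the same image and with local degrees at least $a$ and $b$ converge to $y$, then $e_f(y)\ge a+b$.

We construct, for $0\le j\le\min(e-1,h-2)$, a closed subvariety $S_j\subset Y$ of codimension at most $j$ on which $e_f\ge j+1$. Put $S_0=Y$. Suppose that $S_j$ is given, with $j+1<e$ and $j\le h-3$. If $e_f\ge j+2$ on $S_j$, take $S_{j+1}=S_j$.

Otherwise let $S$ be the normalization of $S_j$, and put $D=Y\times_XS$. The map $\pi_1(Y)\to\Pi$ is surjective by hypothesis, so $D$ is connected by Theorem~\ref{main.1}. Since $Y\times S$ is normal, $D$ has property $(P_{\dim S})$, by Grothendieck's theorem as in Section~\ref{sec:LG}. The graph of $S\to Y$ is an irreducible component of $D$. It is not the only one, because $e_f=j+1<e$ at a general point of $S_j$. So it meets another component in dimension at least $\dim S-1$. On the image of this intersection in $Y$ we have $e_f\ge j+2$. This gives $S_{j+1}$, and proves the first assertion.

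Assume now that $e\le h-2$, and let $Y'\to Y$ be a connected finite \'etale cover. Let $X'\to X$ be the cover which corresponds to the image of $\pi_1(Y')$. All local degrees of $Y'\to X'$ are at most $e$, and $e<h-1$. By the first assertion, $Y'\to X'$ has degree at most $e$. It factors through the variety $Y\times_XX'$, which has degree $e$ over $X'$. So $Y'=Y\times_XX'$. Thus every connected finite \'etale cover of $Y$ comes from $X$, and $\pi_1(Y)\to\Pi$ is injective. \qed

\begin{remark}\label{rem:sharp}
Let $X$ be the Siegel modular variety of degree $m$ and level $N\ge3$. Let $Y_1$ be the normalization of a component of the locus of products of an elliptic curve with a principally polarized abelian variety of dimension $m-1$. This locus has codimension $m-1$, and the image of $\pi_1(Y_1)$ in $\Pi$ is not open. So Theorem~\ref{main.1} fails for $Y_1\times X\to X\times X$. Moreover, each component of the locus determines a symplectic plane in $(\Z/N\Z)^{2m}$. Two components are disjoint if their planes are distinct and not orthogonal. So non-emptiness fails in codimension $2m-2$.
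\end{remark}

\begin{thebibliography}{99}

\bibitem{Barth} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. \textbf{92} (1970).

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{Boxer} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, Ph.D. thesis, Harvard University, 2015, arXiv:1507.05922.

\bibitem{BT} F.~Bruhat and J.~Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, II: groupes unitaires}, Bull. Soc. Math. France \textbf{115} (1987).

\bibitem{Debarre} O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. \textbf{467} (1995).

\bibitem{SGA4h} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

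\bibitem{Faltings} G.~Faltings, \emph{Formale Geometrie und homogene R\"aume}, Invent. Math. \textbf{64} (1981).

\bibitem{FH} W.~Fulton and J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. \textbf{110} (1979).

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, in Lecture Notes in Math. 862, Springer, 1981.

\bibitem{GL} T.~Gaffney and R.~Lazarsfeld, \emph{On the ramification of branched coverings of $\bbP^n$}, Invent. Math. \textbf{59} (1980).

\bibitem{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

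\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Harashita} S.~Harashita, \emph{Ekedahl--Oort strata contained in the supersingular locus and Deligne--Lusztig varieties}, J. Algebraic Geom. \textbf{19} (2010).

\bibitem{Hoeve} M.~Hoeve, \emph{Ekedahl--Oort strata in the supersingular locus}, J. London Math. Soc. \textbf{81} (2010).

\bibitem{KL} J.~Koll\'ar and A.~Landesman, \emph{A Fulton--Hansen theorem for almost homogeneous spaces}, arXiv:2010.01726.

\bibitem{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.

\bibitem{Larsen} M.~E.~Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. \textbf{19} (1973).

\bibitem{LO} K.-Z.~Li and F.~Oort, \emph{Moduli of supersingular abelian varieties}, Lecture Notes in Math. 1680, Springer, 1998.

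\bibitem{MS} G.~Mondello and R.~Salvati Manni, \emph{Universally irreducible subvarieties of Siegel moduli spaces}, arXiv:2105.03861.

\bibitem{Oort} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem{PlR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PrR} G.~Prasad and A.~Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre}, arXiv:0809.1622.

\bibitem{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton University Press, 1996.

\bibitem{Sommese} A.~J.~Sommese, \emph{Complex subspaces of homogeneous complex manifolds, II: homotopy results}, Nagoya Math. J. \textbf{86} (1982).

\bibitem{TXY} Y.~Terakado, J.~Xue and C.-F.~Yu, \emph{On the supersingular locus of Shimura varieties for quaternionic unitary groups}, arXiv preprint, November 2023.

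\bibitem{Venky} T.~N.~Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. \textbf{125} (2001).

\bibitem{ViW} E.~Viehmann and T.~Wedhorn, \emph{Ekedahl--Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. \textbf{356} (2013).

\bibitem{VoW} I.~Vollaard and T.~Wedhorn, \emph{The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$, II}, Invent. Math. \textbf{184} (2011).

\end{thebibliography}

\end{document}
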